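\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cI{\mathcal I}\def\cJ{\mathcal J}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cQ{\mathcal Q}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\sfH{\mathsf H}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\F{\mathbb F}\def\E{\mathbb E}
\def\SL{\mathrm{SL}}\def\Sym{\mathrm{Sym}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}

\begin{document}

\title{The M\"obius function is orthogonal to Kloosterman sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of El Abdalaoui, Shparlinski and Steiner that Kloosterman sums, viewed as a function of the modulus, do not correlate with the M\"obius function. In fact, we obtain cancellation over the squarefree moduli $m\le X$ with exactly $k$ prime factors, for every $k$ of order $\log\log X$. The main tool is a bilinear estimate in which both variables are factors of the modulus.
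\end{abstract}

\keywords{Kloosterman sum, M\"obius function, parity problem, bilinear form}
\subjclass[2020]{11L05, 11L07, 11N37, 11T23}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

The Kuznetsov formula gives strong cancellation among Kloosterman sums when the modulus runs over the multiples of a given integer. In the language of sieves this is {\it Type~I\/} information, and it is subject to the parity problem: it is compatible with the sign of a Kloosterman sum being dictated by the parity of the number of prime factors of its modulus. To exclude this one needs {\it Type~II\/} information, that is, bounds on bilinear forms in two factors of the modulus. The absence of such bounds is a basic obstacle to the horizontal Sato--Tate conjecture of Katz.

El Abdalaoui, Shparlinski and Steiner~\cite[Conjecture~2.1]{ESS} have conjectured that no such parity bias exists. Here we establish a Type~II estimate and use it to prove their conjecture unconditionally.

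\subsection{Set-up}

Throughout, $a\ne0$ is a fixed integer. With $\overline x$ denoting the inverse of $x$ modulo $m$, and $\omega(m)$ the number of distinct prime factors of $m$, put
$$
\cK_m(a)=\frac1{\sqrt m}\sum_{x\in(\Z/m\Z)^*}\exp\Big(2\pi i\,\frac{ax+\overline x}{m}\Big),
\qquad \cK_m^*(a)=\frac{\cK_m(a)}{2^{\omega(m)}}.
$$
As in~\cite{ESS}, we compare
$$
\sfH_{a,\xi}(X)=\sum_{m\le X}\xi(m)\cK_m(a)
\qquad\text{with}\qquad
\overline\sfH_a(X)=\sum_{m\le X}|\cK_m(a)|,
$$
and we define $\sfH^*_{a,\xi}$ and $\overline\sfH^*_a$ in the same way from $\cK^*_m(a)$. The definition of $\cK^*_m(a)$ is printed in~\cite{ESS} with an absolute value. We omit it, since~\cite[Conjecture~2.2]{ESS} predicts cancellation in $\sum_m\cK_m^*(a)$. We make no claim about correlations between $\mu(m)$ and $|\cK_m(a)|$.

For squarefree $m$ and $u\in\Z$ we write
$$
T_m(u)=\begin{cases}\cK_m(a\overline u^2),&\gcd(u,m)=1,\\ 0,&\text{otherwise}.\end{cases}
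$$
This function is real and has period $m$, and $T_m(1)=\cK_m(a)$. The Weil bound and the Chinese remainder theorem give, when $mn$ is squarefree,
\begin{equation}\label{eq:twist}
|T_m(u)|\le2^{\omega(m)},\qquad T_{mn}(u)=T_m(nu)\,T_n(mu).
\end{equation}

\subsection{Notation}

The symbols $O$, $\ll$ and $\asymp$ have their usual meaning. Unless we say otherwise, implied constants may depend on all parameters which are called fixed, and $X$ is large in terms of these parameters. The letter $p$ denotes a prime, $P^+(m)$ and $P^-(m)$ are the largest and the least prime factors of $m$ (with $P^+(1)=1$ and $P^-(1)=\infty$), and $n\sim N$ means $N<n\le2N$. A sum $\sum^\flat$ is restricted to squarefree integers. Finally,
$$
\kappa=\frac{8}{3\pi}=0.848\ldots,\qquad \cL=\log\log X,\qquad
N_k(X)=\frac{X}{\log X}\,\frac{(\kappa\cL)^k}{k!}.
$$

\section{Main results}

\subsection{Previous results}

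The earlier work closest to ours is of three kinds.

\begin{itemize}
\item {\it Linear sums.} Kuznetsov~\cite{Kuz} has proved $\sfH_{a,\mathbf 1}(X)\ll X^{2/3+o(1)}$ for $a\ge1$. Power savings are also known for periodic weights~\cite{BM,St} and for $\xi=\mu^2$~\cite{ESS}. None of these weights is sensitive to the parity of $\omega(m)$.

\item {\it Absolute values.} Sharpening bounds of Fouvry and Michel~\cite{FM1}, Xi~\cite{Xi} and Jiang and Lau~\cite{JL} have recently determined the order of the benchmark sum:
$$
\overline\sfH_a(X)\asymp X(\log X)^{\kappa-1}.
$$
By~\cite{JL} one also has $\overline\sfH^*_a(X)\asymp X(\log X)^{\kappa/2-1}$. As far as we know, no bound of smaller order has been obtained for $\sfH_{a,\mu}(X)$ or $\sfH^*_{a,\mu}(X)$.

\item {\it Almost prime moduli.} Fouvry and Michel~\cite{FM2} have shown that $\cK_m(1)$ changes sign infinitely often on squarefree $m$ with at most $23$ prime factors. Recent preprints reduce this number to four~\cite{XL} and to three~\cite{Three}. These theorems do not prescribe the number of prime factors, or its parity. Drappeau and Maynard~\cite{DM} have obtained cancellation over prime moduli, but only assuming that Landau--Siegel zeros exist.
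\end{itemize}

\subsection{New results}

Our first result confirms~\cite[Conjecture~2.1]{ESS}.

\begin{theorem}\label{thm:mu}
For any fixed integer $a\ne0$, as $X\to\infty$ we have
$$
\sfH_{a,\mu}(X)=o\big(\overline\sfH_a(X)\big)
\qquad\text{and}\qquad
\sfH^*_{a,\mu}(X)=o\big(\overline\sfH^*_a(X)\big).
$$
More generally, for any fixed $z>0$, uniformly over all complex sequences with $|\xi_k|\le z^k$,
\begin{equation}\label{eq:general}
\sumf_{m\le X}\xi_{\omega(m)}\cK_m(a)=o\big(X(\log X)^{\kappa z-1}\big).
\end{equation}
\end{theorem}

The reason is that cancellation takes place for each number of prime factors separately.

\begin{theorem}\label{thm:k}
Fix $a\ne0$ and $0<\eps<1$. Uniformly over integers $k$ with
\begin{equation}\label{eq:range}
\eps\log\log X\le k\le\eps^{-1}\log\log X,
\end{equation}
we have
$$
\sumf_{\substack{m\le X\\ \omega(m)=k}}\cK_m(a)=o\big(N_k(X)\big),
\qquad\text{whereas}\qquad
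\sumf_{\substack{m\le X\\ \omega(m)=k}}|\cK_m(a)|\asymp N_k(X).
$$
\end{theorem}

For $k=1$, the first assertion would be the first moment of the horizontal Sato--Tate conjecture. Our method does not reach bounded $k$, and it does not give the power saving which is suggested in~\cite{ESS} as a possible strengthening of the conjecture.

To state the Type~II estimate, consider the intervals
\begin{gather*}
\cI_1(Y)=(Y,Y^2],\qquad \cI_2(Y)=(Y^4,Y^5],\qquad \cI_3(Y)=(Y^9,Y^{10}],\\
\cI_4(Y)=(Y^{30},Y^{31}],\qquad \cI_5(Y)=(Y^{32},Y^{33}],\qquad
\cJ_i=\big(\exp(\cL^{i+1}),\exp(\cL^{i+2})\big].
\end{gather*}
Let $\cQ_J(Y)$ be the set of products of $J+4$ primes, one from each of $\cJ_1,\dots,\cJ_J$ and $\cI_2(Y),\dots,\cI_5(Y)$. If $J$ is fixed and $Y$ is a fixed positive power of $X$, then
\begin{equation}\label{eq:Q}
\max\cQ_J(Y)\le Y^{80},\qquad 1\ll\sum_{q\in\cQ_J(Y)}\frac1q\ll(\log\cL)^J\ll\log X.
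\end{equation}
Let $\cB_\delta(Y)$ be the set of squarefree $b\in(X^{1-\delta/2},X]$ which can be written as
\begin{equation}\label{eq:b}
b=sn_1n_2n_3,\qquad s\in\cI_1(Y)\text{ prime},\qquad n_1,n_2,n_3\le X^{1/2-\delta}.
\end{equation}

\begin{theorem}\label{thm:II}
Fix $a\ne0$, $A>0$, $0<\delta<1/100$ and $0<\eta\le\delta/200$, and let $Y=X^\eta$. For every sufficiently large fixed $J$, uniformly over $1\le B\le X$ and complex weights $|\beta_b|\le1$, we have
$$
\sum_{q\in\cQ_J(Y)}\frac1q\,\Bigg|\sum_{\substack{b\in\cB_\delta(Y),\ b\le B\\ \gcd(b,q)=1}}\beta_b\,\cK^*_{qb}(a)\Bigg|\ll\frac{B}{(\log X)^A}.
$$
\end{theorem}

The factorisations look special, but for suitable parameters most squarefree $m\le X$ with $P^+(m)\le\sqrt X$ possess one.

\subsection{Our approach and its sources}

By~\eqref{eq:twist}, the factor of $\cK_m(a)$ belonging to a divisor $n$ depends only on the pair $(n,\,m/n\bmod n)$. We treat these pairs as vertices carrying unknown values, and the moduli as edges. When there are many more edges than vertices, no choice of the unknown values can correlate with edge weights that are almost independent (Lemma~\ref{lem:graph}). We use this twice. The first time, the independence comes from Deligne's theorem, and the outcome is that the sums $T_q(b)$ for different $b$ are almost independent as the {\it modulus\/} $q$ varies (Lemma~\ref{lem:corr}). This is the input for the second application, which gives Theorem~\ref{thm:II}. The moduli with a prime factor above $\sqrt X$ are then recovered from Type~I sums. In that step the inequality $\kappa<1$ is essential to our argument.

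Lemma~\ref{lem:graph}, and the way in which vertices are paired after the Cauchy inequality in Section~\ref{sec:II}, are adapted from the spectral refutation of random and semirandom constraint systems~\cite{CGL,GKM}. In that setting, limited independence has been exploited by Guruswami, Lyu and Yuan~\cite{GLY}. Graphs generated by small prime factors appear in the work of Tao~\cite{Tao} and of Helfgott and Radziwi{\l}{\l}~\cite{HR} on the Chowla conjecture. The plan of combining Type~I sums of level $1/2$ with bilinear forms is that of Duke, Friedlander and Iwaniec~\cite{DFI}.

\section{Preliminaries}

\subsection{Complete and incomplete sums in the vertical aspect}

For squarefree $d$ let
$$
\varrho(d)=\frac1{\varphi(d)}\sum_{u\bmod d}|T_d(u)|.
$$
By~\eqref{eq:twist}, $\varrho$ is multiplicative and $\varrho(p)\le2$. We use the vertical Sato--Tate law of Katz in its version for cosets of the squares, see~\cite[Section~2 and Lemme~2.4]{FM1}: as $p\to\infty$, the numbers $T_p(u)$, $u\in\F_p^*$, become equidistributed for the measure $\frac1{2\pi}\sqrt{4-t^2}\,dt$, and
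\begin{equation}\label{eq:rho}
\varrho(p)=\kappa+O(p^{-1/4}).
\end{equation}

The next bound is of a familiar type, see~\cite{FKM}, but we need it uniformly in the number of factors.

\begin{lemma}\label{lem:complete}
Let $p\nmid2a$, and let $f_1,\dots,f_n\in\F_p[y]$ be squarefree polynomials of degree $1$ or $2$ with $f_1\ne\pm f_i$ for $i\ge2$. Then
$$
\Big|\sum_{y\in\F_p}T_p(f_1(y))\cdots T_p(f_n(y))\Big|\le8^n\sqrt p.
$$
\end{lemma}

\begin{proof}
The Kloosterman sheaf on $\mathbb G_m$ is lisse of rank $2$ and pure of weight $0$, with trace function $-\cK_p(x)$ and geometric monodromy group $\SL_2$. It is tame at $0$. After the substitution $x=t^2$, the wild inertia group at $\infty$ acts through the Artin--Schreier characters attached to $\pm2t$. For these facts see~\cite[4.1.1, 10.4.5 and 11.1]{Katz}.

Let $\cF_i$ be its pullback under $y\mapsto a/f_i(y)^2$ to the affine curve $f_1\cdots f_n\ne0$. Since $\SL_2$ is connected, it is also the geometric monodromy group of $\cF_i$. The sheaf $\Sym^2\cF_i$ is wildly ramified exactly at the zeros $y_0$ of $f_i$, where its nontrivial wild characters are attached to
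$$
\pm\frac{4\sqrt a}{f_i'(y_0)(y-y_0)}.
$$
Hence the geometric isomorphism class of $\Sym^2\cF_i$ determines $f_i$ up to sign.

Let $G\subseteq\SL_2^n$ be the geometric monodromy group of $\bigoplus\cF_i$. Its Lie algebra is a subrepresentation of $\mathfrak{sl}_2^n=\bigoplus\Sym^2\cF_i$ which projects onto the first summand. All summands are irreducible and the first occurs with multiplicity one, so the Lie algebra contains it. Thus $G\supseteq\SL_2\times1\times\dots\times1$, and $\bigotimes\cF_i$ has no geometric coinvariants. Only $H^1_c$ therefore contributes to the trace formula. There are at most $2n$ finite singularities, with all breaks at most $1$, and the sheaf is tame at $\infty$. The Euler--Poincar\'e formula gives $\dim H^1_c\le4n2^n\le8^n$, and Deligne's theorem~\cite{De} finishes the proof.
\end{proof}

Periodic factors can be removed by the $q$-analogue of van der Corput's method, as in~\cite{GR}.

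\begin{cor}\label{cor:incomplete}
Under the assumptions of Lemma~\ref{lem:complete}, let $F(y)=\prod_iT_p(f_i(y))$. Fix $L\ge1$, and let $G_1,\dots,G_L:\Z\to[-1,1]$ have periods $q_1,\dots,q_L\le Q$ coprime to $p$. For any interval $\cI$ containing at most $N$ integers, uniformly in $n$,
$$
\sum_{y\in\cI}F(y)G_1(y)\cdots G_L(y)\ll8^n\big(Np^{-2^{-L-1}}+pQ\big).
$$
\end{cor}

\begin{proof}
Replace $y$ by $y+h_1q_1+\dots+h_Lq_L$ and average over $0\le h_j<p$. The error is $O(2^npQ)$. For a given $y$, the factor $G_j$ does not depend on $h_j$. Hence $L$ applications of the Cauchy inequality bound the $2^L$th power of the average over $h_1,\dots,h_L$ by
$$
p^{-L-1}\sum_{\mathbf t\in\F_p^L}\ \sum_{x\in\F_p}\ \prod_{\mathbf e\in\{0,1\}^L}F(x+\mathbf e\cdot\mathbf t).
$$
For each $i$, a comparison of zeros shows that the identity $f_1(x)=\pm f_i(x+t)$ holds for at most two $t\in\F_p$. So Lemma~\ref{lem:complete}, with $2^Ln$ polynomials, applies to the sum over $x$ for all but a proportion $2^{L+1}n/p$ of the vectors $\mathbf t$. The display is therefore at most $2\cdot8^{2^Ln}p^{-1/2}$.
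\end{proof}

\subsection{Linear sums in the horizontal aspect}

Our only spectral input is~\cite[Corollary~3.2]{ESS}, which states that for some $\gamma\le7/32$,
$$
\sum_{m\le X,\ q\mid m}\cK_m(a)\ll X^{1/2}(Xq^{-2})^\gamma(Xq)^{o(1)}.
$$
Using this for $q\le\sqrt X$ and the Weil bound for $q>\sqrt X$, we see that the sum is $\ll X^{3/4+o(1)}q^{-1/2}$ for all $q$.

\begin{lemma}\label{lem:I}
For fixed $0<\tau<1/2$ we have
$$
\sum_{e\le X^{1/2-\tau}}\Big|\sumf_{m\le X,\ e\mid m}\cK_m(a)\Big|\ll X^{1-\tau/5}.
$$
\end{lemma}

\begin{proof}
Write $\mu^2(m)=\sum_{d^2\mid m}\mu(d)$. For $d\le X^{\tau/4}$ use the above bound with $q=\mathrm{lcm}(e,d^2)\ge e$. For $d>X^{\tau/4}$ use the Weil bound and the fact that $m$ has $X^{o(1)}$ divisors $e$. Each range contributes at most $X^{1-\tau/4+o(1)}$.
\end{proof}

\subsection{Sums of absolute values}

We use the classical upper bound sieve, see~\cite[Chapter~6]{IK}: for $y>d$, $z>1$ and $\gcd(c,d)=1$,
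\begin{equation}\label{eq:sieve}
\#\{n\le y:\ n\equiv c\bmod d,\ P^-(n)>z\}\ll\frac{y}{\varphi(d)\log\min\{z,y/d\}}.
\end{equation}
The following bound of Nair--Tenenbaum type~\cite{NT} is close to a special case of~\cite[Theorem~3.1]{JL}. We include the short proof.

\begin{lemma}\label{lem:upper}
Let $f\ge0$ be a function on the squarefree integers with $f(pm)\le Cf(m)$ whenever $p\nmid m$, where $C\ge1$. Then, for all $x\ge2$ and $u\in\Z$,
$$
\sumf_{m\le x}f(m)|T_m(u)|\ll_C\frac{x}{\log x}\sumf_{d\le x}\frac{f(d)\varrho(d)}d.
$$
\end{lemma}

\begin{proof}
List the prime factors of $m$ in increasing order, let $d$ be the largest initial product not exceeding $x^{1/4}$, and write $m=dn$. If $P^-(n)>x^{1/8}$, put $j=7$. Otherwise define $j\ge8$ by $x^{1/(j+1)}<P^-(n)\le x^{1/j}$, and note that then $d>x^{1/8}$ and $P^+(d)\le x^{1/j}$. In both cases $\omega(n)\le j$, so
$$
f(m)|T_m(u)|\le(2C)^jf(d)|T_d(nu)|.
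$$
By~\eqref{eq:sieve}, given values of $j$ and $d$ contribute
$$
\ll j(2C)^j\,\frac x{\log x}\,\frac{f(d)\varrho(d)}d.
$$
This is acceptable for $j=7$. For $j\ge8$ put $\theta=8j\log(4C)/\log x$. Then
$$
1\le(4C)^{-j}d^\theta=(4C)^{-j}\sum_{e\mid d}\prod_{p\mid e}(p^\theta-1).
$$
Since $f(d)\le C^{\omega(e)}f(d/e)$, the sum of $f(d)\varrho(d)/d$ over the relevant $d$ is at most
$$
(4C)^{-j}\prod_{p\le x^{1/j}}\Big(1+\frac{2C(p^\theta-1)}p\Big)\sumf_{d\le x}\frac{f(d)\varrho(d)}d.
$$
The product is $O_C(1)$, because $p^\theta-1\ll_Cj\log p/\log x$ in its range. It remains to sum over $j$.
\end{proof}

Fix $0<\delta<1/100$ and integers $I,J\ge1$, and put $Y_i=X^{\delta/200^i}$. We call a squarefree integer $m\le X$ {\it regular\/} if
\begin{itemize}
\item[(R1)] it has no prime factor in $(X^{1/4-2\delta},X^{1/4}]\cup(X^{1/2-\delta},X]$;
\item[(R2)] it has a prime factor in each of $\cJ_1,\dots,\cJ_J$;
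\item[(R3)] for some $1\le i\le I$, it has a prime factor in each of $\cI_1(Y_i),\dots,\cI_5(Y_i)$.
\end{itemize}
All the intervals occurring here are disjoint. Let $\cE$ be the set of squarefree $m\le X$ with $P^+(m)\le\sqrt X$ which are not regular.

For $k$ as in~\eqref{eq:range} and a multiplicative function $\psi$ with $0\le\psi(p)\le2$, we set
\begin{equation}\label{eq:Psi}
\Psi(m)=\sum_{\substack{de=m\\ \omega(d)\in\{k-1,k\}}}\psi(e),
\qquad
\Pi(\psi)=\exp\Big(\kappa\sum_{p\le X}\frac{\psi(p)}p\Big).
\end{equation}

\begin{lemma}\label{lem:anatomy}
Uniformly in $k$ and $\psi$ as above, in $u\in\Z$ and in $X^{1/3}\le x\le X$, we have
\begin{align}
\sumf_{m\le x}\Psi(m)|T_m(u)|&\ll\frac xX\,\Pi(\psi)N_k(X),\label{eq:an1}\\
\sum_{m\in\cE}\Psi(m)|\cK_m(a)|&\ll\big(\delta+e^{-cI}+o(1)\big)\Pi(\psi)N_k(X).\label{eq:an2}
\end{align}
The implied constants and $c>0$ depend only on $a$ and $\eps$.
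\end{lemma}

\begin{proof}
Let $C=4/\eps$, and put $f_k(d)=C^{\omega(d)-k}$ if $\omega(d)\le k$ and $f_k(d)=0$ otherwise. Then $\Psi\le C(f_k*\psi)$, and we prove both bounds for the convolution $f_k*\psi$ in place of $\Psi$.

Let $\chi$ be one of the following: the constant $1$; the indicator function of having no prime factor in a given $\cJ_i$; the indicator function of the failure of (R3). Then $\chi(de)\le\chi(d)$, so $\chi\cdot(f_k*\psi)\le(\chi f_k)*\psi$. The last function satisfies the hypothesis of Lemma~\ref{lem:upper} with the constant $C+2$. In view of~\eqref{eq:rho}, we obtain
\begin{equation}\label{eq:an3}
\sumf_{m\le x}\chi(m)(f_k*\psi)(m)|T_m(u)|\ll\frac{x\,\Pi(\psi)}{\log X}\sumf_{d\le X}\frac{\chi(d)f_k(d)\varrho(d)}d.
\end{equation}
Let $\cS$ be the set of primes in the intervals which define $\chi$. Let $\Lambda_1$ and $\Lambda_2$ be the sums of $\varrho(p)/p$ over $p\in\cS$ and over the other $p\le X$, respectively. Then $\Lambda_1+\Lambda_2=\kappa\cL+O(1)$ and $\Lambda_1=o(\cL^{1/2})$. Hence $z=k/\Lambda_2$ lies in $[\eps,C/2]$, and
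$$
\Lambda_2^k=(\Lambda_1+\Lambda_2)^ke^{-z\Lambda_1+o(1)}\ll(\kappa\cL)^k\prod_{p\in\cS}\Big(1+\frac{z\varrho(p)}p\Big)^{-1}.
$$
Write $d=d_1d_2$, where $d_1$ is the part of $d$ composed of primes in $\cS$. Given $d_1$ and $\omega(d)=k-j$, the sum of $\varrho(d_2)/d_2$ is at most
$$
\frac{\Lambda_2^{k-j-\omega(d_1)}}{(k-j-\omega(d_1))!}\le\frac{\Lambda_2^k}{k!}\,z^{j+\omega(d_1)}.
$$
We sum this over $j\ge0$ with the weight $C^{-j}$, and then over $d_1$. It follows that the right-hand side of~\eqref{eq:an3} is
$$
\ll\frac xX\,\Pi(\psi)N_k(X)\cdot\mathrm{Prob}\big(\chi(d_1)=1\big),
$$
where $d_1$ is now a random integer which contains each $p\in\cS$ independently with probability $z\varrho(p)/(p+z\varrho(p))$.

The choice $\chi=1$ gives~\eqref{eq:an1}. The sum of $1/p$ over $\cJ_i$ tends to infinity, so (R2) fails with probability $o(1)$. The sum of $1/p$ over each $\cI_j(Y_i)$ is at least $\log(33/32)+o(1)$, so (R3) fails with probability at most $e^{-cI}$. Finally, if $m\in\cE$ violates (R1), then $m=pn$ with $p\le\sqrt X$ in a set of primes whose reciprocals have sum $O(\delta)+o(1)$. We have
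$$
(f_k*\psi)(m)|\cK_m(a)|\ll(f_k*\psi)(n)|T_n(p)|,
$$
and we apply the case $\chi=1$ with $x=X/p$ and $u=p$.
\end{proof}

For the matching lower bound we use moduli with three large prime factors, as in~\cite{FM1,Xi}.

\begin{lemma}\label{lem:lower}
In the range~\eqref{eq:range} we have
$$
\sumf_{m\le X,\ \omega(m)=k}|\cK_m(a)|\asymp N_k(X),
$$
and $N_k(X)\gg X(\log X)^{-A_0}$ for some $A_0$ depending only on $\eps$.
\end{lemma}

\begin{proof}
The last assertion follows from $k!\le k^k$, and the upper bound follows from~\eqref{eq:an1} with $\psi(p)=0$.

Let $d$ run over the squarefree integers up to $X^{0.01}$ with $k-3$ prime factors, and put
$$
Z=\frac X{\log X}\sum_d\frac{\varrho(d)}d.
$$
Choose $k-3$ primes independently from $(p_0,X^\gamma]$ with probabilities $\varrho(p)/(\Lambda p)$, where $\Lambda=\kappa\cL+O_{p_0,\gamma}(1)$ is the normalising factor. Two of them coincide with probability $O_\eps(1/p_0)$, and the logarithm of their product has mean $O_\eps(\gamma\log X)$. So for a large fixed $p_0$ and a small fixed $\gamma$, the product is an admissible $d$ with probability at least $1/2$. Thus $\sum_d\varrho(d)/d\ge\Lambda^{k-3}/(2(k-3)!)$, and $Z\gg N_k(X)$.

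Now consider the moduli $m=dp_1p_2p_3\le X$ with
$$
X^{0.29}<p_1\le X^{0.3}<p_2\le X^{0.31},\qquad p_3>X^{0.32}.
$$
The upper limit $X/(dp_1p_2)$ for $p_3$ lies in $[X^{0.38},X^{0.41}]$. We apply the Bombieri--Vinogradov theorem to $p_3$, for each $p_1$, $p_2$ and each dyadic range of $d$. Since $|T_d|\le2^k\le(\log X)^{1/\eps}$, the error terms total $O(X(\log X)^{-A_0-1})$, and we obtain
\begin{equation}\label{eq:low}
\sum_m|T_d(p_1p_2p_3)|\gg Z.
\end{equation}
Fix a small $\theta>0$, and consider the terms with $|T_{p_i}(m/p_i)|<\theta$ for a given $i$. The integer $n=m/(dp_i)$ has $P^-(n)>X^{0.29}$, and by the vertical Sato--Tate law it lies in one of at most $\theta p_i$ classes modulo $p_i$. As $dp_i\le X^{0.42}$, we may apply~\eqref{eq:sieve} modulo $dp_i$. These terms therefore contribute
$$
\ll\sum_d\ \sum_{X^{0.29}<p_i\le X^{0.41}}\frac{\theta\varrho(d)X}{dp_i\log X}\ll\theta Z
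$$
to~\eqref{eq:low}, with a constant independent of $\theta$. For small $\theta$ we can discard them. The remaining terms satisfy $|\cK_m(a)|\ge\theta^3|T_d(p_1p_2p_3)|$, by~\eqref{eq:twist}.
\end{proof}

\subsection{Graphs with almost independent weights}

Consider a finite bipartite multigraph with at most $V$ vertices. Each edge $e$ has ends $e^-$ and $e^+$ and a mass $\nu(e)\in(0,1]$, and the total mass is at most $E$. Each edge also carries two distinct {\it labels}. We assume that at any vertex, any given label is carried by at most two of the incident edges.

\begin{lemma}\label{lem:graph}
Let $r\ge1$ be an integer, and let $W$ be a random function from the edges to $[-1,1]$. Suppose that
$$
|\E\,W(e_1)\cdots W(e_{4r})|\le\theta
$$
whenever some label is carried by $e_i$ for exactly one index $i$. Then, for any $d>0$,
$$
\E\max_x\Big|\sum_e\nu(e)W(e)x(e^-)x(e^+)\Big|\le dV+E\Big(\theta^{1/(4r)}+8V^{1/(2r)}(r/d)^{1/2}\Big),
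$$
where the maximum is over all functions $x$ from the vertices to $[-1,1]$.
\end{lemma}

\begin{proof}
We may assume that the total mass equals $E$ and that no vertex is isolated. Let $\deg u$ be the mass of the edges at $u$, and call $u$ {\it heavy\/} if $\deg u\ge d$. The edges having an end which is not heavy contribute at most $dV$. We redefine $W$ to be zero on them, which preserves the hypothesis.

Consider the random walk which starts at $u$ with probability $\pi(u)=\deg u/(2E)$, and leaves a vertex $u$ along $e$ with probability $\nu(e)/\deg u$. The operator
$$
(Ax)(u)=\frac1{\deg u}\sum_{e\ni u}\nu(e)W(e)\,x(\text{other end of }e)
$$
is self-adjoint on $L^2(\pi)$, and our sum is $E\langle x,Ax\rangle$. Since $\|x\|\le1$, the spectral theorem and the H\"older inequality give
$$
|\langle x,Ax\rangle|^{2r}\le\langle x,A^{2r}x\rangle\le\sum_{u,v}|A_{uv}|,
\qquad A_{uv}=\sum_{\gamma}P(\gamma)\prod_{e\in\gamma}W(e).
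$$
Here $\gamma$ runs over the walks of length $2r$ from $u$ to $v$ through heavy vertices, and $P(\gamma)$ is the probability of $\gamma$, including that of its starting point. Put $P_{uv}=\sum_\gamma P(\gamma)$, so that $\sum_{u,v}P_{uv}\le1$.

Call a pair of walks {\it degenerate\/} if no label occurs at exactly one of their $4r$ steps. By the hypothesis,
$$
\E A_{uv}^2\le\theta P_{uv}^2+D_{uv},
$$
where $D_{uv}$ is the sum of $P(\gamma)P(\gamma')$ over the degenerate pairs of walks as above.

To bound $\sum D_{uv}$, generate two independent walks, one after the other. In a degenerate pair, the $8r$ occurrences of labels involve at most $4r$ distinct labels. So at least $2r$ steps carry a label which has been seen at an earlier step. Given the past, a step from a heavy vertex does this with probability at most $2\cdot8r/d$. Hence
$$
\sum_{u,v}D_{uv}\le2^{4r}(16r/d)^{2r}=(64r/d)^{2r}.
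$$
The Cauchy inequality now gives $\E\sum_{u,v}|A_{uv}|\le\theta^{1/2}+V(64r/d)^r$, and we take the $2r$th root.
\end{proof}

\subsection{Correlations in the horizontal aspect}

The next lemma is the heart of the argument.

\begin{lemma}\label{lem:corr}
Fix $A>0$, $0<\eta<1/200$ and an integer $L\ge1$, and let $Y=X^\eta$. For every sufficiently large fixed $J$ we have
$$
\sum_{q\in\cQ_J(Y)}\frac1q\prod_{j=1}^LT_q(b_j)G_j(q)\ll(\log X)^{-A},
$$
uniformly over positive integers $b_1,\dots,b_L\le X$ with $b_1\notin\{b_2,\dots,b_L\}$, and over periodic functions $G_j:\Z\to[-1,1]$ with periods at most $Y^2$.
\end{lemma}

\begin{proof}
{\it Step 1: localisation.} Write $q=\sigma spmn$, where $\sigma$ is the product of the primes from $\cJ_1,\dots,\cJ_J$, and $s,p,m,n$ are the primes from $\cI_2(Y),\dots,\cI_5(Y)$, in this order. Only $O(1)$ values of $p$ divide the nonzero integer
$$
b_1\cdots b_L\prod_{j\ge2}(b_1^2-b_j^2),
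$$
and they contribute $O(Y^{-8})$. We fix any other value of $p$.

We restrict to dyadic ranges $s\sim S$, $m\sim M$, $n\sim N$, where
$$
Y^4\le S\le Y^5,\qquad Y^{30}\le M\le Y^{31},\qquad Y^{32}\le N\le Y^{33}.
$$
We also cut each $\cJ_i$ into intervals whose endpoints have ratio between $2$ and $4$, and divide the primes of each such interval into blocks of between $t_0$ and $2t_0$ elements, where $t_0=\lceil(\log X)^{1/2}\rceil$. Choosing one block in each $\cJ_i$ confines $\sigma$ to a set $\Sigma$ of $t\asymp(\log X)^{J/2}$ integers, all of the same order as $\sigma_0=\min\Sigma$. The point of using short blocks is that
$$
R=\mathrm{lcm}\,\Sigma\le\exp(2Jt_0\cL^{J+2})=X^{o(1)}.
$$
By~\eqref{eq:twist}, the corresponding part of our sum is $O(|Z|/(p\sigma_0SMN))$, where
$$
Z=\sum_{\sigma\in\Sigma}\ \sum_{s\sim S}\ \sum_{m\sim M}\ \sum_{n\sim N}x_m(\sigma sn)\,y_n(\sigma sm)\,z_{\sigma s}(mn)\,F(\sigma smn).
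$$
Here $s,m,n$ are primes, each of $x_m,y_n,z_c$ is a function $\Z\to[-1,1]$ whose index is a period, and
$$
F(u)=2^{-L}\prod_{j=1}^LT_p(b_ju)G_j(pu).
$$
The sum of $t/(p\sigma_0)$ over all choices of $p,\Sigma,S,M,N$ is $O((\log X)^4)$. So it is enough to show that
\begin{equation}\label{eq:goal}
Z\ll t^{1-c_0}SMN\log X,
\end{equation}
with $c_0>0$ depending only on $\eta$ and $L$. We set $x_m=0$ unless $m\sim M$ is prime, and put $U=N/M$, so that $Y\le U\le Y^3$.

\smallskip
{\it Step 2: elimination of $y_n$.} Insert the redundant condition $\gcd(n,Rs)=1$, apply the Cauchy inequality over the $O(N^2)$ pairs $(n,\,\sigma sm\bmod n)$, and extend the sum over $n$ to all integers $n\sim N$. This gives
\begin{equation}\label{eq:cauchy}
Z^2\ll N^2\sum_{s,s'\sim S}Z(s,s'),
\end{equation}
where, with $c=\sigma s$, $c'=\sigma's'$ and $Q=Rss'$,
$$
Z(s,s')=\sum_{\sigma,\sigma'\in\Sigma}\ \sum_{\substack{m,m',n\\ cm\equiv c'm'\bmod n}}x_m(cn)\,x_{m'}(c'n)\,W
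$$
and
\begin{equation}\label{eq:W}
W=\mathbf 1_{n\sim N}\,\mathbf 1_{\gcd(n,Q)=1}\,z_c(mn)\,z_{c'}(m'n)\,F(cmn)\,F(c'm'n).
\end{equation}
If $s=s'$, then $n$ divides $\sigma m-\sigma'm'$, which is less than $N$ in absolute value. Hence $m=m'$ and $\sigma=\sigma'$. These terms contribute $O(tSMN^3)=O((tSMN)^2/Y)$ to~\eqref{eq:cauchy}. From now on we fix $s\ne s'$.

\smallskip
{\it Step 3: parametrisation by linear forms.} Put
$$
h=Q/c,\qquad h'=Q/c',\qquad H=RS/\sigma_0,\qquad D=H/U.
$$
Then $h\asymp h'\asymp H\le Y^{5+o(1)}$ and $D\ge Y$. Also $h\ne h'$, and $\gcd(h,h')$ divides $R$.

For $n$ coprime to $Q$, the congruence $cm\equiv c'm'\pmod n$ is equivalent to $m\overline h\equiv m'\overline{h'}\pmod n$. So it holds if and only if
$$
m=hl+\lambda n,\qquad m'=h'l+\lambda'n
$$
for some integers $l,\lambda,\lambda'$, and these are unique if we require $0\le\lambda<h$. In terms of the vectors $v=(h,\lambda)$, $v'=(h',\lambda')$, $w=(0,1)$ and $\ell=(l,n)$, we have
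\begin{equation}\label{eq:forms}
m=\ell\cdot v,\quad m'=\ell\cdot v',\quad n=\ell\cdot w,\qquad
\det(v,w)=h,\quad\det(v',w)=h'.
\end{equation}
In a nonzero term, $v$ and $v'$ are primitive because $m$ and $m'$ are coprime to $Q$, and
$$
\det(v,v')=h\lambda'-h'\lambda=(hm'-h'm)/n\ll D.
$$
Call $(\sigma,\sigma',\lambda,\lambda')$ a {\it configuration\/} if $0\le\lambda<h$, the vectors $v,v'$ are primitive, and $h\lambda'-h'\lambda$ satisfies this bound. Given $\sigma$ and $\sigma'$, the determinant is a multiple of $\gcd(h,h')\le D$, and each value arises from $\gcd(h,h')$ pairs $(\lambda,\lambda')$ at most. So there are $O(t^2D)$ configurations. Distinct configurations give $\SL_2(\Z)$-inequivalent triples $(v,w,v')$, since $h,h'$ are invariants and the stabiliser of $w$ shifts $(\lambda,\lambda')$ by multiples of $(h,h')$.

Thus $Z(s,s')$ is a sum over configurations of a sum over all $\ell\in\Z^2$, with $m,m',n$ given by~\eqref{eq:forms}. The inner sum does not change when we replace $(v,w,v')$ by an $\SL_2(\Z)$-equivalent triple. The lattice
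$$
\{(\ell\cdot v,\ \ell\cdot w/U):\ \ell\in\Z^2\}\subset\R^2
$$
has covolume $h/U\asymp D$ and no nonzero vector shorter than $1/U$. For each configuration we choose an equivalent triple for which $(v_1,w_1/U)$ and $(v_2,w_2/U)$ form a reduced basis of this lattice. Their lengths have orders $D_1$ and $D_2$, where $D_1$ is a power of $2$ and
$$
D_1D_2=D,\qquad 1/U\ll D_1\ll D_2\ll H.
$$
Using also the identity $hv'=h'v+\det(v,v')w$, we get
\begin{equation}\label{eq:box}
v_i,\ v_i'\ll D_i,\qquad w_i\ll UD_i\qquad(i=1,2).
\end{equation}
There are $O(\log X)$ possible values of $D_1$, and we fix one. A reduced basis is almost orthogonal, so every $\ell$ with $m\sim M$ and $n\sim N$ lies in a rectangle
$$
\cR=\{\ell\in\Z^2:\ |\ell_1|\le CM/D_1,\ |\ell_2|\le CM/D_2\},\qquad\#\cR\asymp M^2/D,
$$
where the constant $C$ does not depend on the configuration. Both sides of $\cR$ exceed $Y^{24}$.

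\smallskip
{\it Step 4: the graph.} Regard each configuration with this value of $D_1$ as an edge of mass $1$, with left end $v$, right end $v'$, and the two labels $(v,w)$ and $(v',w)$. By~\eqref{eq:box} and primitivity, there are $O(D_1D_2+1)=O(D)$ vertices.

We claim that an edge is determined by $\pm w$. Take two edges whose vectors $w$ agree up to sign. After negating one triple if necessary, they have the same $w$. Let $v,\tilde v$ be their left ends and $\sigma,\tilde\sigma$ their first parameters. Then $\det(\sigma v,w)=Rs'=\det(\tilde\sigma\tilde v,w)$, so $\sigma v-\tilde\sigma\tilde v=jw$ with $j\in\Z$. By~\eqref{eq:box},
$$
|j|h=\tilde\sigma|\det(v,\tilde v)|\ll RH/U=o(h).
$$
Hence $j=0$, and $v=\tilde v$ by primitivity. The same argument applies to the right ends. So the two triples are equivalent, which proves the claim. In particular, each label is carried by only one edge.

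For every primitive $v$ choose $v^*\in\Z^2$ with $\det(v,v^*)=1$. If $\det(v,w)=h$, then $w-hv^*\in\Z v$. Hence $cn\equiv Q\,\ell\cdot v^*\pmod m$, and
$$
x_m(cn)=x_{\ell\cdot v}(Q\,\ell\cdot v^*)
$$
depends only on $\ell$ and on the vertex $v$. Likewise $x_{m'}(c'n)$ depends only on $\ell$ and $v'$. So our part of $Z(s,s')$ is at most $\#\cR$ times the quantity bounded in Lemma~\ref{lem:graph}, where the random weight is~\eqref{eq:W} and $\ell$ is uniformly distributed in $\cR$.

\smallskip
{\it Step 5: independence of the weights.} Let $r=\lceil2\log X/\log t\rceil$, so that $r=o(\log X)$. Let $e_1,\dots,e_{4r}$ be edges of which one, say $e_1$, occurs exactly once. The points with $p\mid\ell_2$ form a proportion $O(1/p)$ of $\cR$, so fix $\ell_2\not\equiv0\pmod p$. As a function of $\ell_1$, the product $W(e_1)\cdots W(e_{4r})$ consists of
\begin{itemize}
\item the indicator function of an interval;
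\item one function of period $Q\le Y^{10+o(1)}$ and $L$ functions of periods at most $Y^2$, all bounded by $1$, and all with periods coprime to $p$;
\item $8rL$ factors $T_p(f(\ell_1))$, where
$$
f=b_j\,\frac{Q}{\det(u,w)}\,(\ell\cdot u)(\ell\cdot w),
$$
$1\le j\le L$, and $(u,w)$ runs over the $8r$ occurrences of labels.
\end{itemize}
Since $p\nmid b_jQ$ and $\det(u,w)\mid Q$, each $f$ is squarefree of degree $1$ or $2$ modulo $p$. Its set of zeros determines the unordered pair of points of $\mathbb P^1(\F_p)$ represented by $u$ and $w$.

Let $f_1$ correspond to $j=1$ and to the label $(v,w)$ of $e_1$. We check that $f_1\not\equiv\pm f$ for each of the other polynomials. For the same label this holds because $b_1\not\equiv\pm b_j\pmod p$. Suppose that another occurrence $(\tilde u,\tilde w)$ of a label gives the same pair of points. By~\eqref{eq:box}, any two of our vectors have determinant $O(U^2D)=O(Y^{8+o(1)})$, which is less than $p$. So if they are proportional modulo $p$, they are equal up to sign. Now $\tilde u=\pm w$ is impossible, since $\det(v,\tilde u)\ll D$ while $\det(v,w)\asymp UD$. Thus $\tilde w=\pm w$ and $\tilde u=\pm v$. By Step~4, $(\tilde u,\tilde w)$ must be the other label $(v',w)$ of $e_1$. This contradicts $h\ne h'$.

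Corollary~\ref{cor:incomplete} therefore applies, with $L+1$ periodic functions. As $pQ\le Y^{21}$ and $8^{8rL}=X^{o(1)}$, the hypothesis of Lemma~\ref{lem:graph} holds with
$$
\theta=X^{-c_1},\qquad c_1=2^{-L-3}\eta.
$$
By our choice of $r$ we have $\theta^{1/(4r)}\le t^{-c_1/12}$ and $V^{1/(2r)}\le X^{1/(2r)}\le t^{1/4}$. We apply Lemma~\ref{lem:graph} with $d=t$ and sum over $D_1$, to obtain
\begin{align*}
Z(s,s')&\ll\frac{M^2\log X}{D}\Big(tD+t^2D\big(t^{-c_1/12}+t^{-1/4}(\log X)^{1/2}\big)\Big)\\
&\ll t^{2-c_1/12}M^2(\log X)^2.
\end{align*}
Inserting this in~\eqref{eq:cauchy} gives~\eqref{eq:goal} with $c_0=c_1/24$.
\end{proof}

\section{Proofs of main results}

We deduce Theorem~\ref{thm:mu} from Theorem~\ref{thm:k}, and Theorem~\ref{thm:k} from Theorem~\ref{thm:II}, which is proved last.

\subsection{Proof of Theorem~\ref{thm:mu}}

Put $k_0=\kappa z\cL$. By the concentration of the Poisson distribution,
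$$
\sum_{k_0/2\le k\le2k_0}z^kN_k(X)\asymp X(\log X)^{\kappa z-1}.
$$
So Theorem~\ref{thm:k} shows that the moduli with $k_0/2\le\omega(m)\le2k_0$ make an acceptable contribution to~\eqref{eq:general}. It also shows that
\begin{equation}\label{eq:bench}
\sumf_{m\le X}z^{\omega(m)}|\cK_m(a)|\gg X(\log X)^{\kappa z-1}.
\end{equation}
The other moduli satisfy
$$
z^{\omega(m)}\le2^{k_0/2}(z/2)^{\omega(m)}+2^{-2k_0}(2z)^{\omega(m)}.
$$
By Lemma~\ref{lem:upper} and~\eqref{eq:rho}, they contribute
$$
\ll\frac X{\log X}\Big((\log X)^{\kappa z(1+\log2)/2}+(\log X)^{\kappa z(2-2\log2)}\Big)=o\big(X(\log X)^{\kappa z-1}\big).
$$
This proves~\eqref{eq:general}. The first two assertions follow on taking $\xi_k=(-z)^k$ with $z=1$ and $z=1/2$, and using~\eqref{eq:bench}. \qed

\subsection{Proof of Theorem~\ref{thm:k}}

In view of Lemma~\ref{lem:lower}, only the bound for the signed sum remains to be proved.

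\smallskip
{\it Step 1: regular moduli.} We show that for fixed $\delta$, $I$ and $A$ there is a $J$ such that
\begin{equation}\label{eq:regular}
\sum_{m\le X,\ m\text{ regular}}g(m)\cK_m(a)\ll X(\log X)^{-A},
\end{equation}
uniformly over multiplicative functions $g$ with $|g(p)|\le3$.

The terms with $\omega(m)>C\cL$ contribute at most
$$
2^{-C\cL}\sumf_{m\le X}12^{\omega(m)}\ll X(\log X)^{11-C\log2},
$$
so we can discard them for a suitable $C=C(A)$. We classify the other terms by the least index $i$ for which (R3) holds. Fix $i$ and put $Y=Y_i$.

Each such $m$ can be written as $qb$ with $q\in\cQ_J(Y)$. The number of these representations is $\prod_\cI(1+\omega_\cI(b))$, where $\cI$ runs over the $J+4$ intervals defining $\cQ_J(Y)$, and $\omega_\cI$ counts the prime factors in $\cI$. Conversely, let $q\in\cQ_J(Y)$, and let $b\le X/q$ be squarefree and coprime to $q$. Then $qb$ is one of our moduli if and only if $b$ satisfies (R1), has a prime factor in $\cI_1(Y)$, fails the condition in (R3) for all indices below $i$, and has $\omega(b)\le C\cL-J-4$. These conditions do not involve $q$. So our sum takes the form
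\begin{equation}\label{eq:bilinear}
2^{J+4}\sum_{q\in\cQ_J(Y)}g(q)\sum_{\substack{b\le X/q\\ \gcd(b,q)=1}}\beta_b\,\cK^*_{qb}(a),\qquad|\beta_b|\le6^{C\cL},
\end{equation}
where $\beta_b$ is supported on the integers just described. By~\eqref{eq:Q}, the terms with $b\le X^{1-\delta/2}$ have $qb\le X^{1-\delta/10}$ and are negligible.

The other $b$ belong to $\cB_\delta(Y)$. Indeed, remove a prime $s\in\cI_1(Y)$, start from $n_1=n_2=n_3=1$, and take the remaining prime factors in decreasing order, each time multiplying the currently smallest $n_j$ by the next prime. If the final $n_j$ is $1$ or a prime, then $n_j\le X^{1/2-\delta}$ by (R1). Otherwise its last prime $p$ was preceded by at least three larger ones. So $p\le X^{1/4}$, and hence $p\le X^{1/4-2\delta}$ by (R1). It follows that $n_j\le p(X/p)^{1/3}\le X^{1/2-\delta}$.

Split the range of $q$ into $O(\Delta^{-1}\log X)$ intervals $(Q,(1+\Delta)Q]$, where $\Delta=(\log X)^{-A_1}$. In each of them, replace the condition $b\le X/q$ by $b\le X/Q$. By~\eqref{eq:Q}, this adds $O(\Delta X\log X)$ terms in total. Theorem~\ref{thm:II}, with the exponent $2A_1$, now bounds~\eqref{eq:bilinear} by
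$$
O\Big(6^{C\cL}X\log X\,\big(\Delta+\Delta^{-1}(\log X)^{-2A_1}\big)\Big).
$$
We take $A_1$ large in terms of $A$, and then $J$ large enough for each of $Y_1,\dots,Y_I$. This proves~\eqref{eq:regular}.

\smallskip
{\it Step 2: a truncated divisor sum.} For squarefree $e$ let
$$
\lambda(e)=\sum_{d\mid e,\ \omega(d)=k-1}\mu(e/d),
$$
so that $|\lambda(e)|\le2^{\omega(e)}$. For squarefree $m$ and complex $\alpha$, put
\begin{equation}\label{eq:Falpha}
F_\alpha(m)=\sum_{e\mid m}\lambda(e)e^\alpha=\sum_{\substack{d\mid m\\ \omega(d)=k-1}}d^\alpha\prod_{p\mid m/d}(1-p^\alpha).
\end{equation}
In particular, $F_0$ is the indicator function of $\omega(m)=k-1$. For $\operatorname{Re}\alpha\ge0$, let $\Psi_\alpha$ be the function~\eqref{eq:Psi} formed with $\psi_\alpha(p)=|1-p^{-\alpha}|$. Then
\begin{equation}\label{eq:Fbound}
|F_\alpha(m)|\le m^{\operatorname{Re}\alpha}\Psi_\alpha(m),\qquad
\psi_\alpha(p)\le\min\{|\alpha|\log p,\ 1+p^{-\operatorname{Re}\alpha}\}.
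\end{equation}

Choose once and for all a smooth function $\phi$ which is supported in $[-2,1]$ and equals $1$ on $[-1,0]$. Fix $0<\tau<1/100$. Let $w$ be a smooth compactly supported function with
$$
w(y)=1-\phi\Big(\frac{y-1/2}{\tau}\Big)\quad(0\le y\le1/2),\qquad w(y)=0\quad(y\ge1/2-\tau),
$$
and define
$$
F(m)=\sum_{e\mid m}\lambda(e)\,w\Big(\frac{\log e}{\log X}\Big).
$$
By Lemma~\ref{lem:I} we have $\sum^\flat_{m\le X}F(m)\cK_m(a)\ll X^{1-\tau/6}$. Therefore
\begin{equation}\label{eq:split}
\sumf_{m\le X,\ \omega(m)=k}\cK_m(a)=S_1+S_2+o(N_k(X)),
\end{equation}
where $S_1$ and $S_2$ are the sums of $(\mathbf 1_{\omega(m)=k}-F(m))\cK_m(a)$ over the squarefree $m\le X$ with $P^+(m)>\sqrt X$ and with $P^+(m)\le\sqrt X$, respectively.

\smallskip
{\it Step 3: moduli with a large prime factor.} Let $m=Pn$ with a prime $P>\sqrt X$. Then $n<\sqrt X$ and $F(m)=F(n)$, so
$$
\mathbf 1_{\omega(m)=k}-F(m)=F_0(n)-F(n)=\sum_{e\mid n}\lambda(e)\,\phi\Big(\frac{\log(e/\sqrt X)}{\tau\log X}\Big).
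$$
This vanishes unless $n>X^{1/2-2\tau}$, so only the primes $P<X^{1/2+2\tau}$ contribute. By Fourier inversion, $\phi(y)=\int_\R\widetilde\phi(t)\exp((1+it)y)\,dt$ with a Schwartz function $\widetilde\phi$. Hence, with $\alpha=(1+it)/(\tau\log X)$, the last display equals
$$
\int_\R\widetilde\phi(t)X^{-\alpha/2}F_\alpha(n)\,dt,
$$
and $|X^{-\alpha/2}F_\alpha(n)|\le\Psi_\alpha(n)$ by~\eqref{eq:Fbound}. Splitting the primes at $X^{\tau/(1+|t|)}$ and $X^\tau$, and using~\eqref{eq:Fbound} again, we find
$$
\sum_{p\le X}\frac{\psi_\alpha(p)}p\le2\log(1+|t|)+\log(1/\tau)+O(1).
$$
Thus $\Pi(\psi_\alpha)\ll\tau^{-\kappa}(1+|t|)^2$. Since $|\cK_m(a)|\le2|T_n(P)|$, the bound~\eqref{eq:an1} with $x=X/P$ gives
\begin{equation}\label{eq:S1}
S_1\ll\tau^{-\kappa}N_k(X)\sum_{X^{1/2}<P<X^{1/2+2\tau}}\frac1P\ll\tau^{1-\kappa}N_k(X).
\end{equation}
The implied constant depends only on $a$ and $\eps$.

\smallskip
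{\it Step 4: the remaining moduli.} Write $w(y)=\int_\R\widetilde w(t)\exp(ity)\,dt$ with a Schwartz function $\widetilde w$. Then
$$
F(m)=\int_\R\widetilde w(t)F_\alpha(m)\,dt,\qquad\alpha=\frac{it}{\log X},
$$
and now $\Pi(\psi_\alpha)\ll(1+|t|)^2$. Also $\mathbf 1_{\omega(m)=k}\le\Psi_0(m)$. By~\eqref{eq:Fbound} and~\eqref{eq:an2}, the moduli $m\in\cE$ contribute
\begin{equation}\label{eq:S2}
\ll_{a,\eps,\tau}\big(\delta+e^{-cI}+o(1)\big)N_k(X)
\end{equation}
to $S_2$. By~\eqref{eq:Falpha}, $F_\alpha(m)$ is the coefficient of $z^{k-1}$ in $\prod_{p\mid m}(zp^\alpha+1-p^\alpha)$, while $\mathbf 1_{\omega(m)=k}$ is the coefficient of $z^k$ in $z^{\omega(m)}$. For $|z|=1$ and purely imaginary $\alpha$, both products are multiplicative functions bounded by $3$ at the primes. We integrate~\eqref{eq:regular}, with $A=A_0+1$, over $|z|=1$ and over $t$. This shows that the regular moduli contribute $o(N_k(X))$ to $S_2$.

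Since $\kappa<1$, the bound~\eqref{eq:S1} is an arbitrarily small multiple of $N_k(X)$ if $\tau$ is small. Having chosen $\tau$, we achieve the same in~\eqref{eq:S2} by taking $\delta$ small and $I$ large. We then choose $J$ as in Step~1 and let $X\to\infty$. The theorem follows from~\eqref{eq:split}. \qed

\subsection{Proof of Theorem~\ref{thm:II}}\label{sec:II}

We may assume that the weights $\beta_b$ are real. Choose one factorisation~\eqref{eq:b} for each $b$. As $A$ is arbitrary, it is enough to prove the bound for the set $\cB$ of those $b\in\cB_\delta(Y)$ with $b\sim B$, $s\sim S$ and $n_i\sim N_i$, where $SN_1N_2N_3\asymp B$. For $b\in\cB$ put
$$
v_i(b)=(n_i,\ b/n_i\bmod n_i),\qquad i=1,2,3.
$$
The map $v_i$ takes $O(N_i^2)$ values.

Any two of $v_1(b),v_2(b),v_3(b)$ determine $b$. For example, $v_1(b)$ and $v_2(b)$ determine $n_1$, $n_2$ and the class of $sn_3$ modulo $n_1n_2$. Since $sn_3\le X^{1/2-\delta/2}<\sqrt b$, we have $sn_3<n_1n_2$, so this class determines $sn_3$.

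By~\eqref{eq:twist}, the inner sum in the theorem is
$$
Z_q=\sum_{b\in\cB}w_q(b)\,x_q(v_1(b))\,x_q(v_2(b))\,x_q(v_3(b)),
$$
where
$$
x_q(n,u)=2^{-\omega(n)}T_n(qu),\qquad w_q(b)=2^{-\omega(q)-1}\beta_b\,T_q(b)\,T_s(qb/s)
$$
take values in $[-1,1]$. The condition $\gcd(b,q)=1$ is enforced by the factor $T_q(b)$.

Let $\Delta=B/N_3^2$, so that $\Delta\gg X^\delta$, and let $d(v)$ be the number of $b\in\cB$ with $v_3(b)=v$. Summing over the values $v$ of $v_3$, we have $\sum_v(d(v)+\Delta)\ll B$. The Cauchy inequality therefore gives
\begin{equation}\label{eq:CS2}
Z_q^2\ll\frac B\Delta\sum_{\substack{b,b'\in\cB\\ v_3(b)=v_3(b')}}\nu(b,b')\,w_q(b)w_q(b')\prod_{i=1}^2x_q(v_i(b))\,x_q(v_i(b')),
\end{equation}
where $\nu(b,b')=\Delta/(\Delta+d(v_3(b)))$. The terms with $b=b'$ contribute $O(B^2/\Delta)$.

Regard each remaining pair $(b,b')$ as an edge of mass $\nu(b,b')$ with labels $b$ and $b'$, whose left and right ends are
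$$
\big(v_1(b),v_2(b')\big)\qquad\text{and}\qquad\big(v_1(b'),v_2(b)\big).
$$
The product over $i$ in~\eqref{eq:CS2} is a function of the left end times a function of the right end. The total mass is at most $\sum_v\Delta d(v)\ll\Delta B$. The number of vertices is
$$
V\ll N_1^2N_2^2\ll\Delta B/S^2\ll\Delta B/Y^2,
$$
and $V\le X^2$. If we know an end of an edge and one of $b,b'$, then we know two of the three values $v_i$ for the other, and hence we know the edge. So at any vertex, each label is carried by at most two edges.

We apply Lemma~\ref{lem:graph} with $d=Y$, $r=\lceil4/\eta\rceil$ and $W(b,b')=w_q(b)w_q(b')$, where $q\in\cQ_J(Y)$ is chosen with probability proportional to $1/q$. A product of $4r$ of these weights equals
$$
\prod_{j=1}^{8r}T_q(b_j)G_j(q),\qquad G_j(q)=\tfrac12T_{s_j}(qb_j/s_j),
$$
times a factor which is independent of $q$ and at most $1$ in absolute value. Here $G_j$ has period $s_j\le Y^2$. Suppose that some label $b_j$ occurs exactly once. Then Lemma~\ref{lem:corr} applies with $L=8r$, which does not depend on $J$. Together with~\eqref{eq:Q}, it shows that for large $J$ the hypothesis of Lemma~\ref{lem:graph} holds with $\theta\ll(\log X)^{-8r(A+1)}$. Since $V^{1/(2r)}\le Y^{1/4}$, we conclude that
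$$
\E Z_q^2\ll B^2\Big(\frac1\Delta+\frac1Y+(\log X)^{-2A-2}+Y^{-1/4}\Big)\ll B^2(\log X)^{-2A-2}.
$$
By the Cauchy inequality and~\eqref{eq:Q}, this gives $\sum_q|Z_q|/q\ll B(\log X)^{-A}$. \qed

\end{document}
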